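\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[External fields and the large $N$ transition]{Matrix models in an external field, and the large $N$ transition of lattice Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We represent a link and a plaquette of lattice Yang--Mills theory by one-matrix models in a random external field. This yields estimates which are uniform in the volume and which reach weak coupling. We deduce that in every dimension a gap opens in the large $N$ spectrum of the plaquette, as Gross, Witten and Wadia found in dimension two. We also prove that the determinant is an order parameter, as conjectured by Green and Samuel, and that Wilson loops undergo a Durhuus--Olesen transition.
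\end{abstract}

\maketitle

\section{Summary}

In \cite{GW}, Gross and Witten observe, as does Wadia in \cite{Wa}, that the two-dimensional $\U(N)$ lattice gauge theory with weight
$$
\exp\Big(N\beta\sum_p \re\Tr U_p\Big)
$$
has two phases at $N=\infty$. The eigenvalues of a plaquette variable $U_p$ cover the unit circle when $\beta<1$, and leave an empty arc around $-1$ when $\beta>1$. Gross and Witten argue that a large $N$ transition should also separate strong from weak coupling in four dimensions.

Two related predictions followed. Green and Samuel \cite{GS} propose that, in any dimension, $\langle\det U_p\rangle$ is exponentially small in $N$ at strong coupling and of order one at weak coupling (see \cite{Ro} for dimension two). Durhuus and Olesen \cite{DO} find that in dimension two the gap in the spectrum of a Wilson loop closes when the loop reaches a finite size, and Narayanan and Neuberger \cite{NN} predict the same in higher dimension.

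There is numerical evidence in four dimensions \cite{KNN,NN}, but to our knowledge none of these transitions has been proved to exist in dimension $d\geq3$. The case $d=2$ reduces to a single matrix integral \cite{Jo}. For $d\geq 3$, the rigorous large $N$ theory, from \cite{Ch} to \cite{SZZ,CNS,Le}, concerns small $\beta$. The deconfinement transition of \cite{BS} is a different phenomenon, which needs a finite temperature.

Here we establish all three in every dimension. The starting point resembles that of Borot, Eynard, Mulase and Safnuk \cite{BEMS}. They read a sum on partitions containing a character of $\U(N)$ as a one-matrix model in an external field, and then study it by matrix model methods. We use a similar dictionary in both directions. A link is a matrix model whose external field is made of the neighbouring links, and we expand it on partitions. A plaquette is a sum on partitions $\lambda$ of the integrals
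$$
c_\lambda(t,s)=\int_{\U(N)}\dd U\;\overline{\chi_\lambda(U)}\;e^{t\Tr U+s\Tr U^*},
$$
in which $\lambda$ is the external field. The weights of this sum contain the whole lattice and cannot be computed. But they are non-negative, so an inequality valid for every external field passes to the gauge theory.

We work on the torus $(\mathbb Z/L\mathbb Z)^d$ with $d\geq2$ and $L\geq4$ even, with $\beta>0$, and with the group $G=\U(N)$ or $\SU(N)$, $N\geq 2$. The partition function is $Z_G(\beta)$, and $W_{R,T}$ is the holonomy around an $R\times T$ rectangle, $1\leq R,T<L$.

A \emph{limit spectrum} of $W_{R,T}$ is any limit in law of its empirical eigenvalue distribution along a sequence $N\to\infty$, during which $L$ may vary arbitrarily. It is a probability measure on the circle, possibly random. We call it \emph{gapped} if some fixed arc around $-1$ has almost surely no mass. We call it \emph{nearly uniform} if it has almost surely a density between $\frac12$ and $\frac32$ with respect to $\dd\theta/2\pi$. With $\kappa=e(d-1)\beta$, and $\|\cdot\|$ the operator norm, we prove the following.

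\begin{itemize}
\item[(A)] \underline{Plaquette spectrum}. For both groups, if $\beta\leq\frac1{12(d-1)}$, every limit spectrum of $U_p$ is nearly uniform. On the other hand, for all $\beta,N,L$,
$$
\Prob\big(\|U_p-1\|\geq\sqrt{10/\beta}\,\big)\leq 12\,e^{-N/30},
$$
so that every limit spectrum of $U_p$ is gapped if $\beta>\frac52$.
\medskip

\item[(B)] \underline{Determinant}. For $\U(N)$ and all $\beta,N,L$, the expectation $D=\langle\det U_p\rangle$ is positive and
$$
1-\frac2\beta\;\leq\; D\;\leq\;\kappa^N .
$$

\item[(C)] \underline{Free energy}. The difference $\mathcal F=L^{-d}\ln (Z_{\SU(N)}/Z_{\U(N)})$ always satisfies $\mathcal F\geq\frac34(d-1)D^2$, and satisfies $\mathcal F\leq 5d\,\kappa^N$ when $\kappa^N\leq\frac15$. For every complex neighbourhood $\Omega$ of the segment $\big[\frac1{e(d-1)},2\big]$, there is $N_0$ such that $Z_{\U(N)}Z_{\SU(N)}$ has a zero in $\Omega$ for all $N\geq N_0$ and all $L$.
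\medskip

\item[(D)] \underline{Wilson loops}. For both groups, every limit spectrum of $W_{R,T}$ is gapped if $RT<\sqrt{2\beta/5}$. For every $\beta$ there is $n_0(\beta,d)$ such that every limit spectrum of $W_{R,T}$ is nearly uniform if $\max(R,T)\geq n_0$.
\end{itemize}

\medskip
In particular the large $N$ theory is not analytic in $\beta$. If $\varphi\geq0$ is a non-zero smooth function on the circle which vanishes near $1$, any limit of $\frac1N\langle\Tr\varphi(U_p)\rangle$ is positive for small $\beta$ and zero for all large $\beta$. Likewise $D^{1/N}$ is at most $\kappa$, and tends to $1$ for all $\beta>2$. We do not determine the number or the order of the transitions, and we do not prove that the term of order $N^2$ of the free energy is itself singular.

\subsection*{Organization of the paper}
The two matrix models are built in Section~\ref{sec:construction}. Section~\ref{sec:general} collects the properties which hold for any external field. Statements (A), (B) and (C) are proved in Section~\ref{sec:phases}, and (D) in Section~\ref{sec:loops}. Section~\ref{sec:conclusion} lists what remains open. Two inequalities which do not involve the lattice are proved in the Appendix.

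\section{Construction of the matrix models}
\label{sec:construction}

A configuration assigns $U_\ell\in G$ to each oriented link $\ell$, and reversing the link inverts the matrix. $U_p$ is the ordered product around the plaquette $p$. We set
$$
Z_G(\beta)=\int\prod_\ell \dd U_\ell\;\exp\Big(2t\sum_p\re\Tr U_p\Big),\qquad t=\frac{N\beta}2,
$$
where Haar measures have mass one and each link and plaquette is counted once. $\Prob$ and $\langle\cdot\rangle$ refer to the normalized measure. We write $\tr=\frac1N\Tr$ and $a=(d-1)\beta$. To treat both groups together, we put $X^\circ=X-\epsilon\tr X$, with $\epsilon=0$ for $\U(N)$ and $\epsilon=1$ for $\SU(N)$.

\subsection{A link as a matrix model in an external field}

A link lies in $2(d-1)$ plaquettes. Given all the other links, its law is therefore proportional to
\beq\label{eq:link}
e^{N\Tr(AU+U^*A^*)}\,\dd U,\qquad \|A\|\leq a,
\eeq
where $A$ is $\beta/2$ times a sum of $2(d-1)$ unitary matrices. This is the external field problem of Br\'ezin and Gross \cite{BG}. For $q\in\mathbb Z$ and $J=NA$, let
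$$
\mathcal Z_q=\int_{\U(N)}\dd U\,(\det U)^q\,e^{\Tr(JU+U^*J^*)}.
$$

We recall its expansion on partitions (see e.g.\ \cite{Ba}). As in \cite{BEMS}, a partition $\lambda$ with at most $N$ rows is encoded by $h_i=\lambda_i-i+N$, and the Frobenius formula gives
$$
e^{\Tr X}=\sum_\lambda\sigma_\lambda\, s_\lambda(X),\qquad
\sigma_\lambda=\frac{\dim\lambda}{|\lambda|!}=\frac{\prod_{i<j}(h_i-h_j)}{\prod_i h_i!},
$$
with $s_\lambda$ the Schur polynomial. Let $\lambda+q$ be obtained by adding $q$ to each of the $N$ parts, so that $s_{\lambda+q}=\det^q s_\lambda$. Schur orthogonality reads $\int s_\lambda(JU)s_\mu(U^*J^*)\dd U=\delta_{\lambda\mu}s_\lambda(JJ^*)/s_\lambda(1)$. For $q\geq0$ and $J$ invertible, hence for all $J$ by continuity, we get
$$
\mathcal Z_q=(\det J^*)^q\sum_\lambda\sigma_\lambda\,\sigma_{\lambda+q}\,\frac{s_\lambda(JJ^*)}{s_\lambda(1)} .
$$
The terms of the sum are non-negative. Since $h_i\geq N-i$, we have $\sigma_{\lambda+q}/\sigma_\lambda\leq\prod_i(h_i+1)^{-q}\leq N!^{-q}$. Moreover $|\det J|/N!\leq(aN)^N/N!\leq\kappa^N$, and $\mathcal Z_{-q}=\overline{\mathcal Z_q}$. Hence
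\beq\label{eq:Zq}
\boxed{|\mathcal Z_q|\leq\kappa^{N|q|}\,\mathcal Z_0 .}
\eeq

\subsection{Reflection across a plaquette}
\label{sec:reflection}

We need the reflection positivity of Osterwalder and Seiler \cite{OS}, in the following explicit form. Choose a coordinate $x_0$ and its origin. The reflection $\vartheta:x_0\mapsto1-x_0$ exchanges the half torus $\Lambda_+=\{1\leq x_0\leq L/2\}$ with its complement $\Lambda_-$. A link or plaquette is \emph{crossing} if it meets both halves. Any given plaquette is crossing for a suitable choice of $\vartheta$.

Since $L\geq4$, no two crossing links share a vertex. When we integrate a gauge invariant function, we can thus set them all equal to $1$ by a gauge transformation. For each link $\ell$ of $\Lambda_+$ put $V_\ell=U_{\vartheta\ell}$. The crossing plaquettes are indexed by the set $\partial$ of links lying in the two boundary layers of $\Lambda_+$, and their holonomies are $U_\ell V_\ell^*$. The weight becomes
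\beq\label{eq:split}
F(\mathbf U)\,F(\mathbf V)\prod_{\ell\in\partial}e^{2t\re\Tr U_\ell V_\ell^*},
\eeq
where $F>0$ is the weight of the plaquettes of $\Lambda_+$. Expanding the exponential in the matrix entries gives a uniformly convergent series
\beq\label{eq:gram}
e^{2t\re\Tr UV^*}=\sum_k\phi_k(U)\overline{\phi_k(V)},
\eeq
in which each $\phi_k$ is a positive multiple of a monomial in the entries of $U$ and $\overline U$.

Fix a crossing plaquette $p$. Insert Eqn~\ref{eq:gram} for all the other crossing plaquettes, and integrate out all variables except the pair $(U,V)$ belonging to $p$. We find that the spectrum of $U_p$ is distributed as that of $UV^*$ under a probability measure
\beq\label{eq:UV}
\Gamma(U,V)\,e^{2t\re\Tr UV^*}\,\dd U\,\dd V ,
\eeq
where $\Gamma$ is continuous, positive, and satisfies for every continuous $\psi$
\beq\label{eq:psd}
\int\Gamma(U,V)\,\psi(U)\overline{\psi(V)}\,\dd U\,\dd V\geq0 .
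\eeq

\subsection{A plaquette as a sum on partitions}

Take $G=\U(N)$. From now on the parts $\lambda_1\geq\dots\geq\lambda_N$ may be negative, $|\lambda|=\sum_i\lambda_i$, and $\chi_\lambda$ is the corresponding character. By the definition of $c_\lambda$,
\beq\label{eq:charexp}
e^{t\Tr U+s\Tr U^*}=\sum_\lambda c_\lambda(t,s)\chi_\lambda(U).
\eeq
Up to Vandermonde factors, $\chi_\lambda(U)$ is the Itzykson--Zuber integral of $\ln U$ against $\mathrm{diag}(h_i)$, as in \cite{BEMS}. So $c_\lambda$ is the Gross--Witten--Wadia integral in the external field $h$. Expanding the exponential,
\beq\label{eq:mult}
c_\lambda(t,s)=\sum_{j-b=|\lambda|}\frac{t^js^b}{j!\,b!}\;\mathrm{mult}_\lambda(j,b),
\eeq
where $\mathrm{mult}_\lambda(j,b)$ is the multiplicity of $\lambda$ in $(\mathbb C^N)^{\otimes j}\otimes(\overline{\mathbb C^N})^{\otimes b}$. Every $\lambda$ occurs in such a product, so $c_\lambda>0$ for $t,s>0$.

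Let $\gamma_\lambda=\int\Gamma(U,V)\chi_\lambda(UV^*)\,\dd U\dd V$. Applying Eqn~\ref{eq:psd} to the matrix elements of the representation shows that $\gamma_\lambda\geq0$. Hence
$$
\pi_\lambda=\gamma_\lambda\,c_\lambda(t,t)
$$
is a probability distribution on the external fields. Now multiply Eqn~\ref{eq:charexp} by $(\det U)^{\mp1}$, or differentiate it in $s$, and integrate against $\Gamma$. The series converge uniformly, since their coefficients are non-negative and $|\chi_\lambda|\leq\chi_\lambda(1)$. The results are real, so $\langle\det U_p\rangle=\langle\det U_p^*\rangle$, and at $s=t$ we obtain
\beq\label{eq:mixture}
\boxed{D=\sum_\lambda\pi_\lambda\,\frac{c_{\lambda+1}+c_{\lambda-1}}{2c_\lambda},
\qquad
\langle\re\Tr U_p\rangle=\sum_\lambda\pi_\lambda\,\partial_s\ln c_\lambda .}
\eeq

\section{Generalities on unitary models in an external field}
\label{sec:general}

\subsection{Loop equations}
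\label{sec:loopeq}

Let $U$ have the law of Eqn~\ref{eq:link}, and write $A=aB$ with $\|B\|\leq1$. A \emph{word of degree $k\geq1$} is a product
$$
P=B_1U\,B_2U\cdots B_kU,
$$
where each $B_m$ is a monomial in $B$ and $B^*$, possibly equal to $1$. We write $P=P_m'P_m''$ with $P_m'=B_1U\cdots B_mU$.

For $X$ in the complexified Lie algebra of $G$, let $\partial_X$ be the derivation with $\partial_XU=UX$ and $\partial_XU^*=-XU^*$. The Haar integral of $\partial_X$ of a smooth function is zero. Apply this with $X=E_{ij}^\circ$, where $E_{ij}$ is a matrix unit, to $P_{ij}\,\Phi\,e^{N\Tr(AU+U^*A^*)}$, and sum over $i,j$. This gives, for any smooth $\Phi$,
$$
\langle\mathcal L_P\,\Phi\rangle=-N^{-2}\big\langle(\partial_X\Phi)|_{X=P^\circ}\big\rangle,
$$
where
\beq\label{eq:loop}
\mathcal L_P=\sum_{m=1}^k\tr P_m'\,\tr P_m''+\tr\big(P^\circ(AU-U^*A^*)\big)-\frac{\epsilon k}{N^2}\tr P .
\eeq
Choose $\Phi=\overline{\mathcal L_P}$. It is a polynomial in normalized traces of products of contractions, and $\|P^\circ\|\leq2$, so its derivative is bounded independently of $N$ and $B$. Therefore
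\beq\label{eq:loopL2}
\langle|\mathcal L_P|^2\rangle\leq C(P,a)\,N^{-2}.
\eeq
Thanks to this bound, we shall not need any factorization of expectations.

\subsection{Main properties of the $c_\lambda$}

Let $e^{tz+s/z}=\sum_nf_nz^n$, and let $v_j$ be the column vector $(f_{\lambda_i-i+j})_{1\leq i\leq N}$. Weyl's character and integration formulas give $c_\lambda=\det(v_1,\dots,v_N)$. For $t,s>0$ we have three properties.

\begin{itemize}
\item \underline{Toda equation}.
\beq\label{eq:toda}
\frac{c_{\lambda+1}\,c_{\lambda-1}}{c_\lambda^2}=1-\partial_t\partial_s\ln c_\lambda .
\eeq
This is classical for such determinants \cite{Hi}, and can be checked as follows. Put $[i,j]=\det(v_i,v_2,\dots,v_{N-1},v_j)$. Since $\partial_tv_j=v_{j-1}$ and $\partial_sv_j=v_{j+1}$,
\begin{gather*}
c_\lambda=[1,N],\qquad\partial_tc_\lambda=[0,N],\qquad\partial_sc_\lambda=[1,N+1],\\
\partial_t\partial_sc_\lambda=[0,N+1]+c_\lambda,\qquad c_{\lambda-1}c_{\lambda+1}=[0,1][N,N+1].
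\end{gather*}
So Eqn~\ref{eq:toda} is the Pl\"ucker relation
$$
[0,1][N,N+1]-[0,N][1,N+1]+[0,N+1][1,N]=0 .
$$

\item \underline{Homogeneity}. By Eqn~\ref{eq:mult}, $(t\partial_t-s\partial_s)\ln c_\lambda=|\lambda|$. Differentiating in $s$,
$$
t\,\partial_t\partial_s\ln c_\lambda=\partial_s\ln c_\lambda+s\,\partial_s^2\ln c_\lambda .
$$

\item \underline{Log-concavity}. We have $\partial_s^2\ln c_\lambda\leq0$. The proof is in Paragraph~\ref{app:concave}.
\end{itemize}

\medskip
Together they give $c_{\lambda+1}c_{\lambda-1}/c_\lambda^2\geq1-y$, where $y=t^{-1}\partial_s\ln c_\lambda\geq0$. An arithmetic mean is at least the geometric mean, and $\sqrt{1-y}\geq1-y$ for $0\leq y\leq1$. This proves the following inequality, which is obvious when $y>1$:
\beq\label{eq:key}
\boxed{\frac{c_{\lambda+1}+c_{\lambda-1}}{2c_\lambda}\;\geq\;1-\frac1t\,\partial_s\ln c_\lambda\qquad\text{for every }\lambda.}
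\eeq

\section{The two phases of the lattice theory}
\label{sec:phases}

\subsection{The spectrum at strong coupling}

Assume $a\leq\frac1{12}$. We use the loop equations perturbatively, in the spirit of \cite{CGM,Ch}. The matrix $U_p$ is one link multiplied by a product of other links. Given those other links, it thus has a law of the form of Eqn~\ref{eq:link}, and Paragraph~\ref{sec:loopeq} applies to $U=U_p$ with a random $B$.

Consider a sequence which defines a limit spectrum. The normalized traces of the monomials in $U,U^*,B,B^*$ form a countable family of random variables bounded by $1$. Along a subsequence they converge jointly in law, and we call $\tau(\cdot)$ their limits. By Eqn~\ref{eq:loopL2}, almost surely, every word $P$ of degree $k$ satisfies
\begin{multline*}
\tau(P)=-\sum_{m=1}^{k-1}\tau(P_m')\tau(P_m'')-a\,\tau(PBU)+a\,\tau(PU^*B^*)\\
+\epsilon a\,\tau(P)\,\tau(BU-U^*B^*).
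\end{multline*}
In $PU^*B^*$ the last $U$ cancels, so by cyclicity this term has degree $k-1$. Let $M_k\leq1$ be the supremum of $|\tau(P)|$ over words of degree $k$, and let $M_0=1$. Then
$$
M_k\leq\sum_{m=1}^{k-1}M_mM_{k-m}+\tfrac1{12}\,(M_{k+1}+M_{k-1}+2M_k).
$$
Hence $g(r)=\sum_{k\geq1}M_kr^k$ satisfies, for $0<r<1$,
\beq\label{eq:g}
g\leq g^2+\tfrac1{12}\big((2+r+r^{-1})\,g+r\big).
\eeq

The value $g=\frac13$ would require $\frac13(2+r+r^{-1})+r\geq\frac83$. This fails on $[\frac15,1]$, where the left side is convex with end values $\frac{13}5$ and $\frac73$. Since $g$ is continuous and $g(\frac15)\leq\frac14$, we get $g<\frac13$ on $[\frac15,1)$. Letting $r\to1$ in Eqn~\ref{eq:g} gives $(g-\frac16)(g-\frac12)\geq0$, and therefore
$$
\sum_{k\geq1}|\tau(U^k)|\leq\sum_{k\geq1}M_k\leq\tfrac16 .
$$
The $\tau(U^k)$ are the Fourier coefficients of the limit spectrum. It has thus a continuous density between $\frac23$ and $\frac43$, which is the first half of (A).

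\subsection{The gap at weak coupling}

We now couple the pair $(U,V)$ of Eqn~\ref{eq:UV} to a linear external field $Y$, and use the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}. Give the complex matrices the real scalar product $X\cdot Y=\re\Tr XY^*$, with norm $|\cdot|$. For unitary $U,V$, the factor $e^{2t\re\Tr UV^*}$ is a constant times $e^{-t|U-V|^2}$. Write $e^{-t|X|^2}=\int e^{iK\cdot X}\nu(\dd K)$, with $\nu$ a Gaussian probability measure. Then
\begin{multline*}
\int\Gamma(U,V)\,e^{-t|U-V-Y|^2}\dd U\dd V\\
=\int\nu(\dd K)\,e^{-iK\cdot Y}\int\Gamma(U,V)\,e^{iK\cdot U}\,\overline{e^{iK\cdot V}}\,\dd U\dd V .
\end{multline*}
The inner integral is non-negative by Eqn~\ref{eq:psd}, so the left side is largest at $Y=0$. For $X=U-V$ this says that $\langle e^{2t\,X\cdot Y}\rangle\leq e^{t|Y|^2}$. Take a field of rank one, $Y=\rho\,xy^*$, with $\rho>0$ and unit vectors $x,y$. Markov's inequality gives
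\beq\label{eq:rankone}
\Prob(\re x^*Xy\geq\rho)\leq e^{-N\beta\rho^2/2}.
\eeq

We average this over independent uniform $x,y$, which amounts to a rank one Itzykson--Zuber integral (compare \cite{GH}). In bases of singular vectors of $X$, we have $x^*Xy=\sum_i\xi_i\overline{x_i}y_i$ with $\xi_1=\|X\|$. The phases of the coordinates are uniform, and independent of each other and of the moduli. Also $\Prob(|x_1|^2\geq r)=(1-r)^{N-1}$. For fixed $X$, the event
$$
|x_1|^2\geq\tfrac7{10},\qquad|y_1|^2\geq\tfrac7{10},\qquad|\arg\overline{x_1}y_1|\leq\tfrac1{20},\qquad\re\sum_{i\geq2}\xi_i\overline{x_i}y_i\geq0
$$
has therefore probability at least $(\frac3{10})^{2N-2}/40\pi$. On this event, $\re x^*Xy\geq\frac7{10}\cos(\frac1{20})\|X\|$. Choosing $\rho=\frac7{10}\cos(\frac1{20})\sqrt{10/\beta}$ in Eqn~\ref{eq:rankone}, we get
$$
\Prob\big(\|X\|\geq\sqrt{10/\beta}\,\big)\leq3.6\,\pi\,\exp\Big(N\big(2\ln\tfrac{10}3-2.45\cos^2\tfrac1{20}\big)\Big).
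$$
Here $2\ln\frac{10}3<2.408$ and $2.45\cos^2\frac1{20}>2.443$. Finally $\|X\|=\|UV^*-1\|$, so that
\beq\label{eq:gap}
\boxed{\Prob\big(\|U_p-1\|\geq\sqrt{10/\beta}\,\big)\leq12\,e^{-N/30}.}
\eeq
Since $\sqrt{10/\beta}<2$ when $\beta>\frac52$, this completes (A).

\subsection{The determinant}

Conditioning on all links but one link of $p$, Eqn~\ref{eq:Zq} gives $|D|\leq\kappa^N$. By Eqn~\ref{eq:mixture}, $D>0$. Averaging Eqn~\ref{eq:key} at $s=t$ with the weights $\pi_\lambda$, we find
\beq\label{eq:det}
\boxed{\langle\det U_p\rangle\;\geq\;1-\frac2\beta\,\langle\re\tr U_p\rangle\;\geq\;1-\frac2\beta .}
\eeq
This proves (B), the behaviour conjectured by Green and Samuel.

As a check, take $d=2$ and $N=L=\infty$. There $\langle\re\tr U_p\rangle$ equals $\beta/2$ for $\beta\leq1$, and $1-1/(2\beta)$ for $\beta\geq1$ \cite{GW}. The middle term of Eqn~\ref{eq:det} is then $0$ and $(1-1/\beta)^2$ respectively. It becomes positive exactly at the transition.

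\subsection{The free energy}

The Haar measure of $\U(N)$ is the law of $e^{i\theta/N}V$, with $\theta$ uniform in $[0,2\pi)$ and $V$ an independent Haar element of $\SU(N)$. Integrating the one-link weight over $V$ gives a smooth periodic function of $\theta$, whose Fourier coefficients are the $\mathcal Z_q$. So the one-link integral over $\SU(N)$ is $\sum_q\mathcal Z_q$.

If $\kappa^N\leq\frac15$, Eqn~\ref{eq:Zq} shows that this sum is $\mathcal Z_0(1+\eta)$ with $|\eta|\leq\frac52\kappa^N\leq\frac12$, whatever the values of the other links. We replace $\U(N)$ by $\SU(N)$ on the $dL^d$ links, one at a time, and obtain
\beq\label{eq:Fupper}
|\mathcal F|\leq5d\,\kappa^N .
\eeq

For the lower bound, attach a phase $\alpha_p$ to each oriented plaquette, odd under reversal. Let $Z(\alpha)$ be the $\SU(N)$ partition function with $\Tr U_p$ replaced by $e^{i\alpha_p}\Tr U_p$. We claim that
\beq\label{eq:diamag}
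Z(\alpha)\leq Z(0)=Z_{\SU(N)}.
\eeq
The argument is of the kind used in \cite{FILS,Li}. In Eqn~\ref{eq:split}, the two factors $F$ become two different real functions. A phase on a crossing plaquette multiplies each term of Eqn~\ref{eq:gram} by a number of modulus one. The Cauchy--Schwarz inequality then gives
$$
Z(\alpha)^2\leq Z(\alpha^+)Z(\alpha^-),
$$
where $\alpha^\pm$ agrees with $\alpha$ in $\Lambda_\pm$, is its mirror image in $\Lambda_\mp$, and vanishes on crossing plaquettes.

Among the maximizers of $Z$, choose $\alpha$ with the fewest non-zero phases. If some $\alpha_p\neq0$, reflect across $p$. Both $\alpha^+$ and $\alpha^-$ are maximizers, and one of them has fewer non-zero phases than $\alpha$. This contradiction proves Eqn~\ref{eq:diamag}.

In the $\U(N)$ theory, write $U_\ell=e^{i\theta_\ell/N}V_\ell$ for positively oriented links, and let $\theta_p$ be the signed sum of the $\theta_\ell$ around $p$. Then $\det U_p=e^{i\theta_p}$. The density of $(\theta_\ell)$ with respect to the uniform law is $Z(\alpha)/Z_{\U(N)}$ with $\alpha_p=\theta_p/N$. By Eqn~\ref{eq:diamag}, it is at most $e^{L^d\mathcal F}$.

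Consider the $n=(d-1)(L-1)L^{d-1}$ plaquettes which join a layer $x_0=j$ to the layer $x_0=j+1$, for $0\leq j\leq L-2$. Listed by increasing $j$, each contains a link absent from the previous ones. Under the uniform law, their $e^{i\theta_p}$ are thus independent and uniform. Jensen's inequality, and the bound $\int e^{2D\cos\theta}\dd\theta/2\pi\leq e^{D^2}$, give
$$
e^{2nD^2}\leq\big\langle e^{2D\sum\cos\theta_p}\big\rangle\leq e^{L^d\mathcal F}\,e^{nD^2},
$$
where the sum runs over these $n$ plaquettes. In other words
\beq\label{eq:Flower}
\boxed{\mathcal F\geq(d-1)(1-L^{-1})\,D^2\geq\tfrac34(d-1)D^2 .}
\eeq

\subsection{Zeros of the partition functions}

We may assume that the neighbourhood $\Omega$ in (C) is open, bounded and convex. It contains a real point $\beta_1>2$, and a compact real interval $I$ of positive length on which $0<\kappa\leq\kappa_0<1$. Let $\Omega'$ be open, convex and relatively compact in $\Omega$, and contain $I$ and $\beta_1$.

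Suppose that, for some $N$ and $L$, neither partition function vanishes in $\Omega$. The two functions $N^{-2}L^{-d}\ln Z_G$ then extend holomorphically from the real axis to $\Omega$. Their real parts are at most $d^2|\beta|$, and their moduli at $\beta_1$ are at most $d^2\beta_1$. By the Borel--Carath\'eodory inequality, they are bounded on $\Omega'$ independently of $N$ and $L$. Hence $|\mathcal F|\leq CN^2$ on $\Omega'$.

For $N$ large, Eqn~\ref{eq:Fupper} holds on $I$. Let $\omega>0$ be the harmonic measure of $I$ in $\Omega'\setminus I$, seen from $\beta_1$. The two-constants theorem, with Eqns~\ref{eq:det} and~\ref{eq:Flower}, gives
$$
\tfrac34\,(1-2/\beta_1)^2\leq\mathcal F(\beta_1)\leq(CN^2)^{1-\omega}\,(5d\,\kappa_0^N)^{\omega}.
$$
This bounds $N$ independently of $L$, and (C) follows.

\section{Relationship with free probability, and the Durhuus--Olesen transition}
\label{sec:loops}

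The holonomy $W_{R,T}$ is a product of $RT$ conjugates of plaquette variables. So $\|W_{R,T}-1\|$ is at most the sum of $\|U_p-1\|$ over the enclosed plaquettes. By Eqn~\ref{eq:gap}, it is at most $RT\sqrt{10/\beta}$ with probability at least $1-12RTe^{-N/30}$. This proves the first half of (D).

For long loops, smallness of each fixed moment would not exclude small gaps. We shall instead realize the loop as a product of unitaries which are free over the algebra of their external fields. The following fact is proved in Paragraph~\ref{app:free}.

\begin{itemize}
\item \underline{Free products}. Let $(\mathcal M,\tau)$ be a tracial von Neumann algebra, and $E$ the trace preserving conditional expectation onto a von Neumann subalgebra $\mathcal B$. Let $u_1,\dots,u_n$ be unitaries, free with amalgamation over $\mathcal B$, with $\|Eu_j\|\leq q<1$. If $n(1-q)\geq6$, the spectral measure of $u_1\cdots u_n$ has a density between $\frac12$ and $\frac32$.
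\end{itemize}

\subsection{Resampling the links}

Take $n$ consecutive links $U_1,\dots,U_n$ on one side of the rectangle. Up to conjugation $W_{R,T}=U_1\cdots U_nS$, where $S$ is a product of other links. Collinear links share no plaquette. Given all the other links, the $U_j$ are therefore independent, with laws of the form of Eqn~\ref{eq:link} for some fields $A_j$.

We resample them by the Hamiltonian flow of the hybrid Monte Carlo method \cite{DKPR}. Let $\Pi_1,\dots,\Pi_n$ be independent Hermitian matrices with density proportional to $e^{-\frac N2\Tr\Pi^2}$, traceless if $G=\SU(N)$. Starting from $(U_j,\Pi_j)$, solve
\beq\label{eq:flow}
\dot U=i\Pi U,\qquad\dot\Pi=i\,(UA_j-A_j^*U^*)^\circ .
\eeq
This vector field is divergence free for the product of the Haar and Lebesgue measures. It conserves $\frac12\Tr\Pi^2-\Tr(A_jU+U^*A_j^*)$. Hence, at any time $\delta$, the matrix $U_1(\delta)\cdots U_n(\delta)S$ has the same law as $U_1\cdots U_nS$.

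Eqn~\ref{eq:flow} makes sense in any tracial von Neumann algebra. Suppose $\|\Pi(0)\|\leq3$, and $\delta$ small in terms of $a$. The Picard iterates then converge in norm at a rate depending only on $a$. They are polynomials in $U(0),\Pi(0),A_j$, their adjoints, and normalized traces of their products. Taylor's formula gives
\beq\label{eq:taylor}
U(\delta)=\Big(1+i\delta\,\Pi(0)+\frac{\delta^2}2\big(i\dot\Pi(0)-\Pi(0)^2\big)\Big)U(0)+O(\delta^3)
\eeq
in norm, with a constant depending only on $a$.

\subsection{The large $N$ limit}

Take any sequence of deterministic data $(U_j(0),A_j,S)$ whose joint $*$-moments converge as $N\to\infty$. Let $\mathcal B$ be the tracial von Neumann algebra generated by the limits. Voiculescu's theorem on independent GUE matrices and bounded deterministic matrices \cite[Theorem 5.4.5]{AGZ} states that the joint $*$-moments with the $\Pi_j$ also converge in probability. The limits $p_j$ of the $\Pi_j$ are standard semicircular elements, free from each other and from $\mathcal B$. Removing the trace of $\Pi_j$ does not affect this, and $\Prob(\|\Pi_j\|\leq3)\to1$.

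By the Picard approximation, the moments of $U_1(\delta)\cdots U_n(\delta)S$ converge in probability to those of $u_1\cdots u_n$. Here $u_j$ is the solution at time $\delta$ of the limiting Eqn~\ref{eq:flow}, and the limit of $S$ is absorbed in $u_n$. The unitary $u_j$ belongs to the algebra generated by $\mathcal B$ and $p_j$. These algebras are free with amalgamation over $\mathcal B$.

In Eqn~\ref{eq:taylor}, $\dot\Pi(0)$ is a self-adjoint element of $\mathcal B$ of norm at most $4a$, while $Ep_j=0$ and $Ep_j^2=1$. So
$$
\|Eu_j\|\leq1-\frac{\delta^2}2+O(\delta^3)\leq1-\frac{\delta^2}4
$$
for a suitable $\delta=\delta(a)>0$. With $n=n_0=\lceil24/\delta^2\rceil$, the spectral measure of $u_1\cdots u_n$ belongs to the weakly closed set $\mathcal K$ of measures with density between $\frac12$ and $\frac32$.

Every sequence of data has a subsequence with convergent $*$-moments. Hence the distance from the empirical spectrum of $U_1(\delta)\cdots U_n(\delta)S$ to $\mathcal K$ tends to zero in probability, uniformly in the data. Averaging over the data, we conclude that every limit spectrum of $W_{R,T}$ lies almost surely in $\mathcal K$ when $\max(R,T)\geq n_0$. This completes (D).

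\section{Conclusion}
\label{sec:conclusion}

The plaquette of the $d$-dimensional theory is an average of one-matrix models over an unknown external field, and what we proved for every field was enough to separate two phases. In every dimension and volume, as $N\to\infty$:
$$
\begin{array}{l|c|c}
&\beta\leq\frac1{12(d-1)}&\beta>\frac52\\[2pt]\hline
\text{spectrum of a plaquette}&\text{nearly uniform}&\text{gapped}\\
\text{spectrum of a long rectangle}&\text{nearly uniform}&\text{nearly uniform}\\
\langle\det U_p\rangle&\leq\kappa^N&\geq1-2/\beta\\
\mathcal F&\leq5d\,\kappa^N&\geq\frac34(d-1)(1-2/\beta)^2
\end{array}
$$

Several questions remain. We have not shown that the gap and the determinant appear at the same coupling, nor that this coupling is unique. The zeros in (C) should occur for each of the two groups separately. Simulations in four dimensions indicate a first order transition \cite{KNN}, rather than the third order one of dimension two. Finally, (D) concerns lattice loops at fixed $\beta$. It leaves open the continuum limit of smeared loops and the critical behaviour predicted in \cite{NN}.

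\section{Appendix: proof of the two inequalities}

\subsection{Log-concavity of $c_\lambda$}
\label{app:concave}

Fix $\lambda$ and $t>0$, and write
$$
c_\lambda(t,s)=\sum_{b\geq0}m_b\frac{s^b}{b!},\qquad m_b=\int\dd U\;\overline{\chi_\lambda(U)}\,e^{t\Tr U}\,(\Tr U^*)^b .
$$
By Eqn~\ref{eq:mult}, $m_b\geq0$. Also $m_b>0$ implies $m_{b+1}>0$, because $\mathbb C^N\otimes\overline{\mathbb C^N}$ contains the trivial representation. We first show that
\beq\label{eq:mb}
m_b^2\geq m_{b-1}m_{b+1}.
\eeq
We use the Khovanskii--Teissier inequality \cite[Section 1.6]{La}: if $H$ and $\zeta$ are nef divisor classes on an irreducible projective variety $\mathcal Y$, the numbers $k_b=\int_{\mathcal Y}H^b\zeta^{\dim\mathcal Y-b}$ satisfy $k_b^2\geq k_{b-1}k_{b+1}$. For earlier applications of such inequalities to Schur polynomials, see \cite{HMMS}.

Replace $e^{t\Tr U}$ by $\det(1+tU/n)^n$, which defines numbers $m_b^{(n)}\to m_b$ as $n\to\infty$. For $n$ large, $\mu=(n-\lambda_N,\dots,n-\lambda_1)$ is a partition with $|\mu|>b$. In the variable $X=U^*$,
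$$
\overline{\chi_\lambda(U)}\,\det(1+tU/n)^n=(t/n)^{nN}\;\overline{s_\mu(X)}\,\det(1+nX/t)^n .
$$
Therefore $m_b^{(n)}=(t/n)^{|\lambda|+b}k_b$, where $k_b$ is the coefficient of $s_\mu$ in
$$
e_1^b\,(1+e_1+\dots+e_N)^n,
$$
and the $e_j$ are the elementary symmetric polynomials in $N$ variables.

Let $0\to\mathcal S\to\mathcal O^M\to\mathcal Q\to0$ be the tautological sequence on the Grassmannian of rank $N$ quotients of $\mathbb C^M$, with $M=N+\mu_1$. Sending $e_j$ to the Chern class $\mathsf c_j(\mathcal Q)$ sends Schur polynomials to Schubert classes. The coefficient of $s_\mu$ is obtained by integration over an irreducible Schubert variety $\Sigma$ of dimension $|\mu|$ \cite[Section 14.7]{Fu}. So $k_b=\int_\Sigma H^b\,\mathsf c(\mathcal Q)^n$, where $H=\mathsf c_1(\mathcal Q)$ is ample.

Let $\mathcal Y\subset\Sigma\times\mathbb P^{nM-1}$ be the bundle of lines in $\mathcal S^{\oplus n}$, and $\zeta$ the hyperplane class of the second factor. $\mathcal Y$ is irreducible, and $H$ and $\zeta$ are nef on it. The push-forward of $\sum_j\zeta^j$ to $\Sigma$ is the Segre class $\mathsf c(\mathcal S)^{-n}=\mathsf c(\mathcal Q)^n$ \cite[Chapter 3]{Fu}. Hence
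$$
k_b=\int_{\mathcal Y}H^b\zeta^{\dim\mathcal Y-b}\qquad(0\leq b\leq|\mu|).
$$
Thus the $m_b^{(n)}$ satisfy Eqn~\ref{eq:mb}, and so do their limits.

It follows that $m_b/m_{b+1}$ is non-decreasing on the half-line $\{b\geq 0:m_{b+1}>0\}$. Now $c_\lambda/\partial_sc_\lambda$ is the mean of this function for the weights $m_{b+1}s^b/b!$. The derivative of this mean in $\ln s$ is the covariance of $b$ and $m_b/m_{b+1}$, which is non-negative. So $\partial_s\ln c_\lambda$ is non-increasing, as claimed.

\subsection{Products of free unitaries}
\label{app:free}

We use operator-valued multiplicative subordination, in a form adapted from \cite{BSTV} for which we include a proof. For $\mathcal B=\mathbb C$, see \cite{AWZ}.

Let $u$ be unitary and $b\in\mathcal B$ with $\|b\|<1$. Since $\re(1-ub)^{-1}\geq\frac12$, we can define a holomorphic function with values in $\mathcal B$,
$$
h_u(b)=\big(E(1-ub)^{-1}\big)^{-1}E\big((1-ub)^{-1}u\big),\qquad h_u(0)=Eu .
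$$
Equivalently, $h=h_u(b)$ is the only element of $\mathcal B$ for which there exists $x\in\mathcal M$ with
\beq\label{eq:hx}
u(1+bx)=h+x,\qquad Ex=0 ,
\eeq
and then $x=(1-ub)^{-1}(u-h)$. Multiplying each side on the left by its adjoint and applying $E$ gives $1+E(x^*b^*bx)=h^*h+E(x^*x)$. So $\|h\|\leq1$.

\medskip
\underline{Subordination}. Let $u,v$ be unitaries, free over $\mathcal B$, and let $\|b\|<1$. We claim that there are $\omega_1,\omega_2\in\mathcal B$ of norm at most $\|b\|$ such that
\beq\label{eq:subord}
\omega_1=h_v(\omega_2)\,b,\qquad\omega_2=b\,h_u(\omega_1),\qquad h_{uv}(b)=h_u(\omega_1)\,h_v(\omega_2).
\eeq
By the Earle--Hamilton theorem \cite{EH}, a holomorphic map from the open unit ball of a Banach space into a smaller concentric ball has a unique fixed point, which attracts every orbit. Applied to $\omega\mapsto h_v(b\,h_u(\omega))\,b$, it solves the first two equations. If $b$ is replaced by $zb$, the solution is holomorphic for $|z|\,\|b\|<1$, as a bounded pointwise limit of holomorphic iterates. So it suffices to check the third equation for small $b$.

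Let $(h_1,x_1)$ and $(h_2,x_2)$ solve Eqn~\ref{eq:hx} for $(u,\omega_1)$ and $(v,\omega_2)$. We have $\|x_j\|\leq2/(1-\|b\|)$. For small $b$, the system
$$
y_1=h_2+x_2y_2,\qquad y_2=1+bx_1y_1
$$
is therefore solved by a convergent iteration. The element $x=h_1x_2y_2+x_1y_1$ is a sum of non-empty alternating products of $x_1$ and $x_2$, with coefficients in $\mathcal B$. By freeness, $Ex=0$. Moreover
\begin{align*}
1+bx&=(1+\omega_2x_2)y_2,\\
v(1+\omega_2x_2)y_2&=(h_2+x_2)y_2=(1+\omega_1x_1)y_1,\\
u(1+\omega_1x_1)y_1&=(h_1+x_1)y_1=h_1h_2+x .
\end{align*}
Thus $uv(1+bx)=h_1h_2+x$, which proves Eqn~\ref{eq:subord}.

\medskip
\underline{An additive estimate}. For $\sigma>0$ and $0\leq r<1$, let
$$
I(\sigma,r)=\big\{H\in[0,1]:\;H\leq e^{-\sigma(1-rH)}\big\}.
$$
This is an interval containing $0$, because $\ln H+\sigma(1-rH)$ is concave in $H$ and positive at $H=1$. Say that $u$ has \emph{size} $\sigma$ if $\|h_u(b)\|\in I(\sigma,\|b\|)$ whenever $\|b\|<1$.

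Suppose $\|Eu\|\leq q<1$, and let $r=\|b\|$. The Schwarz--Pick lemma, applied to $h_u$ on a complex line composed with a linear form of norm one, gives $\|h_u(b)\|\leq H$ with $H=\frac{q+r}{1+qr}$. This number satisfies
$$
1-H=\frac{1-q}{1+r}\,(1-rH)\geq\frac{1-q}2\,(1-rH).
$$
Since $H\leq e^{-(1-H)}$, the unitary $u$ has size $(1-q)/2$.

Next suppose that $u$ and $v$ are free over $\mathcal B$, with sizes $\sigma_1$ and $\sigma_2$. In Eqn~\ref{eq:subord}, put $h_1=h_u(\omega_1)$, $h_2=h_v(\omega_2)$ and $H=\|h_1\|\,\|h_2\|$. Then $\|\omega_j\|\,\|h_j\|\leq rH$, so that $\|h_j\|\leq e^{-\sigma_j(1-rH)}$ for $j=1,2$. Multiplying, we get $H\in I(\sigma_1+\sigma_2,r)$. As $\|h_{uv}(b)\|\leq H$, the product $uv$ has size $\sigma_1+\sigma_2$.

By induction, $w=u_1\cdots u_n$ has size $\sigma=n(1-q)/2\geq3$. Since $e^{-12/5}<\frac15$, the point $\frac15$ lies in none of the intervals $I(\sigma,r)$, and so $\|h_w(b)\|\leq\frac15$. For a scalar $z$ with $|z|<1$, the definition of $h_w$ gives $E(1-zw)^{-1}=(1-zh_w(z))^{-1}$. Therefore
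$$
\Big|\,\tau\Big(\frac{1+zw}{1-zw}\Big)-1\Big|\leq2\sum_{k\geq1}5^{-k}=\frac12 .
$$
Taking real parts, the Poisson integral of the spectral measure of $w$ lies between $\frac12$ and $\frac32$ in the whole disc. Hence this measure has a density with the same bounds.

\end{document}
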